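# Linear Sobolev extension from arbitrary sets, and from every $W^{1,1}$-extension domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $1<p<\infty$, we prove that the trace space of $W^{1,p}(\mathbb R^n)$ on an arbitrary set has a linear extension operator with norm bounded in terms of $n$ and $p$ only. The same holds for $BV(\mathbb R^n)$ and arbitrary measurable sets. We also prove that every $W^{1,1}$-extension domain has a bounded linear extension operator. In contrast, there is a compact Ahlfors $n$-regular set whose $W^{1,1}$ trace space has none.

## 1. Introduction

Linear extension operators are the usual way to transfer results about Sobolev spaces from $\mathbb R^n$ to a subset. For example, Zhu, Yang and Yuan [ZYY] derive Bourgain–Brezis–Mironescu formulas on uniform domains from the operators of Jones [J] and Chua [C]. Such constructions use the geometry of the set. We ask whether any geometry is needed: if functions can be extended at all, can they be extended linearly?

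Throughout, $n\ge2$. We use the norms
$$\|f\|_{W^{1,p}}^p=\|f\|_p^p+\sum_j\|\partial_jf\|_p^p,\qquad \|f\|_{BV}=\|f\|_1+\sum_j|D_jf|(\mathbb R^n).$$
Let $X$ be one of these spaces on $\mathbb R^n$. An *ideal* is a closed subspace $N\subset X$ such that $h\in N$ whenever $h\in X$, $f\in N$ and $|h|\le|f|$ a.e.

The functions vanishing a.e. on a measurable set $S$ form an ideal. For $p>1$, so do the functions whose quasicontinuous representatives vanish quasi-everywhere on an arbitrary set $S$. In either case, the *trace space* $X|_S$ is the quotient by this ideal. An *extension operator* is a right inverse of the quotient map.

An open set $\Omega$ is a *$W^{1,p}$-extension domain* if every $f\in W^{1,p}(\Omega)$ extends to an element of $W^{1,p}(\mathbb R^n)$. The definition for $BV$ is the same.

### Previous results

**General sets.** The case $p=\infty$ is Whitney's theorem, and $p=2$ follows by orthogonal projection. Bounded linear extension operators for $W^{1,p}(\mathbb R^n)|_S$ were constructed:

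- by Shvartsman, for all closed sets when $p>n$ [S2], and for Ahlfors $n$-regular sets when $p>1$ [S1];
- by Tyulenev and Vodop'yanov, for $d$-thick sets when $p>\max\{1,n-d\}$ [TV].

For general compact sets of positive $d$-dimensional content and $\max\{1,n-d\}<p\le n$, Tyulenev [T] obtained linear operators into $W^{1,p-\varepsilon}$. Existence without loss of exponent, for arbitrary closed sets and $1<p\le n$, is posed there as the open Problem A (Q3).

**Domains.** Hajłasz, Koskela and Tuominen [HKT] proved that $W^{1,p}$-extension domains have linear extension operators when $p>1$. They left $p=1$ open. Their proof shows that an extension domain is Ahlfors $n$-regular, meaning $|\Omega\cap B(x,r)|\ge cr^n$ for $x\in\Omega$ and $r\le1$, and then uses the maximal theorem.

For $p=1$, linear operators were known for special classes. These include $(\varepsilon,\delta)$-domains [J], bounded simply connected planar extension domains [KRZ], and, among closed sets, certain fat Sierpiński carpets [GR]. García-Bravo and Rajala [GR, §5] note that linearity is unknown even for planar domains having both a weak $(1,1)$-Poincaré inequality and a linear $BV$-extension operator.

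### New results

**Theorem A.**

1. *Let $1<p<\infty$. For every ideal $N\subset W^{1,p}(\mathbb R^n)$, the quotient map has a linear right inverse of norm at most $C(n,p)$. In particular, $W^{1,p}(\mathbb R^n)|_S$ has such an extension operator for every set $S$.*
2. *For every measurable $S$, the space $BV(\mathbb R^n)|_S$ has a linear extension operator of norm at most $C(n)$.*

**Theorem B.** *Every $W^{1,1}$-extension domain $\Omega\subset\mathbb R^n$ has a bounded linear extension operator $W^{1,1}(\Omega)\to W^{1,1}(\mathbb R^n)$. If each $f$ has an extension of norm at most $A\|f\|$, the operator can be chosen with norm at most $C(n)A^2$.*

**Theorem C.** *There is a compact Ahlfors $n$-regular set $S\subset\mathbb R^n$ with no bounded linear extension operator $W^{1,1}(\mathbb R^n)|_S\to W^{1,1}(\mathbb R^n)$.*

Theorem A answers (Q3) of [T], and Theorem B settles the first-order case left open in [HKT]. Theorem C shows that Theorem A(1) fails at $p=1$ even for regular sets of positive measure, so Theorem B cannot follow from Ahlfors regularity alone. Peetre's classical counterexample [P] concerns a hyperplane.

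Theorem A has three immediate consequences:

- Every $BV$-extension domain has a bounded linear extension operator.
- If $1<q<\infty$ and every function in $W^{1,p}(\Omega)$ extends to $W^{1,q}(\mathbb R^n)$, then a bounded linear operator does so.
- For every open $U$ and $1<p<\infty$, the space $W_0^{1,p}(U)$ is complemented in $W^{1,p}(\mathbb R^n)$, uniformly in $U$.

The first two use the closed graph theorem. The third holds because $W_0^{1,p}(U)$ consists of the functions vanishing quasi-everywhere outside $U$.

Our operators come from duality and compactness and are not explicit. We do not give an intrinsic formula for the trace norm, and we do not treat higher derivatives.

### Method and credits

The central estimate is Proposition 3: finitely many Sobolev functions $u_i$ admit a subordinate partition of unity with
$$\Big\|\sum_i|\nabla\varphi_i|\Big\|_p\le C\big\|\max_i|\nabla u_i|\big\|_p,$$
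where $C$ does not depend on the number of functions. For $p>1$ we use an $A_1$ majorant, as in the extrapolation arguments of [ZYY]. For $p=1$ we prove a partition theorem for $\mathbb Z^n$.

Gluing partitions across scales follows an idea of Lee and Naor [LN]. The convex duality in §5 is modelled on the theory of vertex sparsifiers [MM]. The decomposition in Lemma 7 is in the spirit of the blocking arguments of Johnson–Zippin and Godefroy–Kalton–Li.

## 2. A partition theorem for the lattice

Give $\mathbb Z^n$ its nearest-neighbour edges, and let $|\partial A|$ be the number of edges leaving $A$. Put $\alpha=1-1/n$. We use the isoperimetric inequality $|\partial A|\ge2n|A|^\alpha$ for finite $A$.

Let $U\subset\mathbb Z^n$ be finite and let $d$ be any pseudometric on $U$. Call a subset *small* if its $d$-diameter is at most $1$. For an edge $e=xy$, write $d(e)=d(x,y)$.

**Theorem 1.** *There is a partition of $U$ into small sets such that the number of edges joining different parts is at most*
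$$|\partial U|+C(n)\sum_{e\subset U}d(e).$$

For $n=2$ this follows from the planar decomposition theorem of Klein, Plotkin and Rao [KPR].

For $E\subset U$, let $c(E)$ count the edges from $E$ to $U\setminus E$, and let $b(E)$ count those from $E$ to $\mathbb Z^n\setminus U$. Set
$$\omega(E)=\sum_{x\in E}\ \sum_{y\in U,\ y\sim x}d(x,y),\qquad \mu(E)=\tfrac12b(E)+K\omega(E).$$
Thus $\mu$ is a measure on $U$. The constants, which depend only on $n$, are
$$R=32n,\quad M=4nR^n,\quad \delta=\frac{2^{-n-3}}{M},\quad L=\Big(\frac R\delta+1\Big)^n,\quad K=2^{n+6}LM.$$

**Lemma 2.** *If $U\ne\emptyset$, some nonempty small $A\subset U$ satisfies $c(A)\le\mu(A)$.*

*Proof.* Suppose not. Then each small $A$ satisfies $3c(A)\ge|\partial A|\ge3|A|^\alpha$, and hence
$$\mu(A)+|A|^\alpha\le2c(A).\tag{1}$$
We prove by induction on $v=|E|$ that every $E\subset U$ satisfies
$$\mu(E)+\tfrac12|E|^\alpha\le2c(E).\tag{2}$$
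Since $c(U)=0$, this is a contradiction.

For $v\le1$, (2) follows from (1). Let $v\ge2$, and let $t$ be the largest integer with $t^n<v$. Then $t\ge v^{1/n}/2$. For any lattice cube $q$ with $t^n$ points, the induction hypothesis gives
$$\mu(U\cap q)\le2c(U\cap q)\le2|\partial q|=4nt^{n-1}.$$
Consequently every cube $Q$ of side $Rt$ satisfies
$$\mu(U\cap Q)\le Mv^\alpha.\tag{3}$$

*Step 1: cut into cubes.* The set $E$ contains at most $nv$ edges. By averaging over translations, some tiling by cubes of side $Rt$ cuts at most $nv/(Rt)\le v^\alpha/16$ of them. Call a tile $Q$ *heavy* if $|E\cap Q|>2^{-n}v$. There are fewer than $2^n$ heavy tiles.

*Step 2: almost cover a heavy tile by boundedly many $d$-balls.* Define a pseudometric $D$ on $\mathbb Z^n$ as follows. It equals $\min\{d,1\}$ on $U\times U$, equals $1$ if exactly one point is in $U$, and equals $0$ otherwise. By (3),
$$\sum_{e\subset Q}D(e)\le2Mv^\alpha.$$

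Partition $Q$ into at most $L$ boxes $q$ with sides at most $s=\lceil\delta t\rceil$. Join each ordered pair of points of $q$ by changing the coordinates in order. An edge parallel to a side with $s'\ge2$ points lies on at most $|q|s'/2\le|q|(s-1)$ of these paths. By the triangle inequality and averaging, some $a_q\in q$ satisfies
$$\sum_{x\in q}D(x,a_q)\le(s-1)\sum_{e\subset q}D(e)\le\delta t\sum_{e\subset q}D(e).$$
The sum over all boxes is at most $2M\delta v$. So at most $8M\delta v=2^{-n}v$ points have $D$-distance at least $1/4$ from the chosen point of their box. For every other $x\in U\cap q$, we have $a_q\in U$ and $d(x,a_q)<1/4$.

*Step 3: cut out the balls.* For each $a_q\in U$, averaging over radii in $[1/4,1/2]$ gives a closed $d$-ball about $a_q$ that cuts at most
$$4\sum_{e\subset U\cap Q}d(e)\le4Mv^\alpha/K$$
edges of $U\cap Q$. Remove these balls successively from $E\cap Q$. This produces small sets and a remainder with at most $2^{-n}v$ points. Over all heavy tiles, we cut at most $2^nL\cdot4Mv^\alpha/K=v^\alpha/16$ further edges.

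*Step 4: sum.* We have partitioned $E$, cutting at most $v^\alpha/8$ edges, so that each part $A$ is small or has at most $2^{-n}v$ points. In both cases,
$$\mu(A)+v^{-1/n}|A|\le2c(A).$$
This follows from (1) in the first case and from the induction hypothesis in the second. Summing gives
$$\mu(E)+v^\alpha\le2\big(c(E)+2v^\alpha/8\big),$$
which is (2). ∎

*Proof of Theorem 1.* Write $\omega_U$ to show the dependence on $U$. We prove the bound $|\partial U|+2K\omega_U(U)$ by induction on $|U|$. Take $A$ from Lemma 2 and partition $U'=U\setminus A$ inductively. We have
$$|\partial U'|=|\partial U|-b(A)+c(A),\qquad \omega_{U'}(U')\le\omega_U(U)-\omega_U(A).$$
The total number of cut edges is therefore at most
$$|\partial U|+2K\omega_U(U)+2\big(c(A)-\mu(A)\big),$$
and the last term is nonpositive. ∎

## 3. Partitions of unity

**Proposition 3.** *Let $1\le p<\infty$, $u_1,\dots,u_m\in W^{1,p}(\mathbb R^n)$, $u=\max_iu_i$ and $g=\max_i|\nabla u_i|$. There are nonnegative $\varphi_i\in W^{1,p}(\mathbb R^n)$ such that, almost everywhere,*
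$$\varphi_i=0\text{ on }\{u_i\le0\},\qquad \sum_i\varphi_i\le1,\qquad \sum_i\varphi_i=1\text{ on }\{u\ge1\},$$
*and $\big\|\sum_i|\nabla\varphi_i|\big\|_p\le C(n,p)\|g\|_p$.*

We first prove a version for smooth functions.

**Lemma 4.** *If $u_i\in C_c^\infty(\mathbb R^n)$, there are compactly supported Lipschitz functions $0\le\psi_i\le1$ with*
$$\psi_i=0\text{ on }\{u_i<\tfrac14\},\qquad \sum_i\psi_i\ge1\text{ on }\{u>\tfrac34\},\qquad \Big\|\sum_i|\nabla\psi_i|\Big\|_p\le C(n,p)\|g\|_p.$$

Both statements are trivial if $g=0$, so we assume otherwise.

*Proof for $p=1$.* For $h>0$, give $\mathbb Z^n$ the pseudometric
$$d(x,y)=16\max_i|u_i(hx)-u_i(hy)|,$$
and put $W=\sum_ed(e)$. Since $g$ is continuous with compact support, Riemann sums show that $h^{n-1}W\le C(n)\|g\|_1$ for small $h$. Also take $h$ so small that each $u_i$ oscillates by less than $1/8$ on each cell of $h\mathbb Z^n$.

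By averaging, some $\tau\in(1/2,5/8)$ makes the finite set $U=\{x:u(hx)>\tau\}$ satisfy $|\partial U|\le W$. Partition $U$ by Theorem 1. Assign to each part an index $i$ such that $u_i(hx)>1/2$ at one of its points. Then $u_i(hx)>7/16$ throughout that part.

Let $U_i$ be the union of the parts with index $i$. Then $\sum_i|\partial U_i|\le C(n)W$. Define
$$\psi_i(x)=\sum_{z\in U_i}\prod_{j=1}^n\big(1-|x_j/h-z_j|\big)_+ .$$
The support and covering conditions follow from the choice of $h$. Finally, $\|\nabla\psi_i\|_1\le h^{n-1}|\partial U_i|$, which gives the estimate. ∎

*Proof for $p>1$.* Put $q=(1+p)/2$ and $w=(\mathcal M(g^q))^{1/q}$, where $\mathcal M$ is the centred maximal operator. Then $w$ is positive, bounded and continuous, with $w\ge g$ and $\|w\|_p\le C\|g\|_p$. Write $w_B$ for its average over a ball $B$. The Coifman–Rochberg theorem [CR] gives
$$w_B\le C\inf_Bw\quad\text{for every ball }B.\tag{4}$$

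For $j\in\mathbb Z$, set
$$a_j(x)=2^jw_{B(x,2^j)},\qquad P_j(x)=\sum_{k\le j}a_k(x).$$
For a ball $B$ of radius $2^j$, put $a_B=2^jw_B$. Let $\rho_B(x)$ be the infimum of $\int_\gamma w\,ds$ over rectifiable curves from $x$ to $\mathbb R^n\setminus2B$. This function is Lipschitz and $|\nabla\rho_B|\le w$ a.e.

There is $\Lambda=\Lambda(n,p)\ge1$ such that, for $x\in B$,
$$P_{j+1}(x)\le\Lambda P_j(x),\qquad \Lambda^{-1}a_j(x)\le a_B\le\Lambda a_j(x),\qquad P_j(x)\le\Lambda2^jw(x),\tag{5}$$
$$|u_i(x)-(u_i)_B|\le\Lambda P_j(x),\qquad \Lambda^{-1}P_j(x)\le\rho_B(x)\le\Lambda P_j(x).\tag{6}$$
Indeed, (5) follows from (4). Both $|u_i(x)-(u_i)_B|$ and $\rho_B(x)$ are at most
$$C\int_{B(x,2^{j+2})}\frac{w(y)}{|x-y|^{n-1}}\,dy\le C'P_{j+2}(x),$$
by integrating along rays from $x$ and averaging. For the lower bound on $\rho_B$, any admissible curve crosses every annulus $2^{k-1}\le|y-x|<2^k$ with $k\le j$. By (4), that crossing costs at least a fixed multiple of $a_k(x)$.

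For each $j$, choose a family of balls of radius $2^j$, with overlap at most $C(n)$, whose concentric halves cover $\mathbb R^n$. Choose cutoffs $0\le\zeta_B\le1$, supported in $B$ and equal to $1$ on $\frac12B$, with $|\nabla\zeta_B|\le C2^{-j}$.

Put $\tau=1/(16\Lambda^4)$. Fix a Lipschitz function $0\le\chi\le1$ that equals $1$ on $[\tau/\Lambda,2\Lambda^2\tau]$ and vanishes outside $I=[\tau/(2\Lambda),4\Lambda^2\tau]$. Define
$$\psi_B=\Lambda\tau^{-1}a_B\,\zeta_B\,\chi(\rho_B).$$

Call $B$ *active at $x$* if $x\in B$ and $\rho_B(x)\in I$. In that case $\tau/(2\Lambda^2)\le P_j(x)\le4\Lambda^3\tau$, so
$$2^{-j}\le Cw(x),\qquad |u_i(x)-(u_i)_B|\le\tfrac14\quad\text{for all }i.\tag{7}$$
The sum of $a_j(x)$ over those $j$ with $P_j(x)\le4\Lambda^3\tau$ is itself at most $4\Lambda^3\tau$. Hence $\sum_{B\text{ active at }x}a_B\le C$, and almost everywhere
$$\sum_B|\nabla\psi_B(x)|\le C\sum_{B\text{ active at }x}a_B\,w(x)\le Cw(x).\tag{8}$$

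Now suppose $u(x)>3/4$. We have $P_j(x)\to0$ as $j\to-\infty$. By (6), $P_j(x)\ge2\tau$ for large $j$, since the averages of $u_i$ over large balls tend to zero. Let $j_0$ be the last index with $P_j(x)\le\tau$, and $j_1$ the first with $P_j(x)\ge2\tau$.

For $j_0<j\le j_1$ we have $\tau<P_j(x)\le2\Lambda\tau$. Thus $\zeta_B(x)\chi(\rho_B(x))=1$ for at least one chosen ball of radius $2^j$. It follows that
$$\sum_B\psi_B(x)\ge\tau^{-1}\sum_{j_0<j\le j_1}a_j(x)\ge1.\tag{9}$$

Assign each ball with $\max_i(u_i)_B\ge1/2$ to an index attaining the maximum, and discard the other balls. Put
$$\psi_i=\min\Big\{1,\sum_{B\text{ assigned to }i}\psi_B\Big\}.$$
Only finitely many terms are nonzero, because (7) bounds their radii below and the $u_i$ have compact support. By (7), $\psi_i$ vanishes on $\{u_i<1/4\}$, and no ball contributing to (9) was discarded. Estimate (8) finishes the proof. ∎

*Proof of Proposition 3.* Approximate $u_i$ in $W^{1,p}$ by $\tilde u_i\in C_c^\infty$. Let $\tilde\psi_i$ be given by Lemma 4 for the $\tilde u_i$, and set
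$$e=\max_i|u_i-\tilde u_i|,\qquad \psi_i=(\tilde\psi_i-4e)_++\min\{(u_i)_+,4me\}.$$
If $u_i\le0$ and $\tilde\psi_i>0$, then $e\ge1/4$. So $\psi_i=0$ on $\{u_i\le0\}$.

Suppose $u_k\ge1$ at a point. If $4me\ge1$ there, then $\psi_k\ge1$. Otherwise $\tilde u_k>3/4$, and $\sum_i\psi_i\ge(1-4me)+4me=1$.

As the approximation improves, $e$ and $\min\{(u_i)_+,4me\}$ tend to zero in $W^{1,p}$, by continuity of the lattice operations. A sufficiently close approximation therefore gives $\|\sum_i|\nabla\psi_i|\|_p\le C(n,p)\|g\|_p$. Take $\varphi_i=\psi_i/\max\{1,\sum_k\psi_k\}$, for which $\sum_i|\nabla\varphi_i|\le2\sum_i|\nabla\psi_i|$. ∎

## 4. Moving a Sobolev map into a subspace

Let $(Y,|\cdot|)$ be a finite-dimensional normed space. For $F\in W^{1,p}(\mathbb R^n;Y)$, write
$$|\nabla F|=\sum_j|\partial_jF|,\qquad \|F\|^p=\int|F|^p+\sum_j\int|\partial_jF|^p.$$
If $\Phi:Y\to\mathbb R$ is $1$-Lipschitz, then $|\nabla(\Phi\circ F)|\le|\nabla F|$ a.e.

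**Proposition 5.** *Let $1\le p<\infty$ and let $V\subset Y$ be a subspace. For each $F\in W^{1,p}(\mathbb R^n;Y)$ there is $G\in W^{1,p}(\mathbb R^n;V)$ with*
$$\|G\|\le C(n,p)\|F\|,\qquad |G-F|\le C(Y,V)\operatorname{dist}(F,V)\quad\text{a.e.}$$

The first constant is independent of $Y$ and $V$.

*Proof.* First suppose $|F|\le r$, and put $\delta=\operatorname{dist}(F,V)$. For $k\in\mathbb Z$, choose a finite $2^{k-3}$-net $\{y_{ki}\}_i$ in
$$\{y:|y|\le r,\ 2^{k-1}\le\operatorname{dist}(y,V)\le2^{k+1}\}.$$
Let $v_{ki}\in V$ be a nearest point to $y_{ki}$. The functions
$$u_{ki}=\big(2-2^{3-k}|F-y_{ki}|\big)_+$$
belong to $W^{1,p}$ and vanish outside $Z_k=\{2^{k-2}<\delta<2^{k+2}\}$. For each $k$, Proposition 3 gives functions $\varphi_{ki}$, also vanishing outside $Z_k$, with
$$\Big\|\sum_i|\nabla\varphi_{ki}|\Big\|_p\le C2^{-k}\big\||\nabla F|\big\|_{L^p(Z_k)}.\tag{10}$$

Let $\theta_k=(1-|\log_2\delta-k|)_+$, with $\theta_k=0$ where $\delta=0$. Then $\sum_k\theta_k=1$ on $\{\delta>0\}$ and $|\nabla\theta_k|\le C2^{-k}|\nabla F|$. Where $\theta_k>0$, some $u_{ki}$ is at least $1$, so $\sum_i\varphi_{ki}=1$. Define
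$$H_k=\theta_k\sum_i\varphi_{ki}(v_{ki}-F).$$
On $\{u_{ki}>0\}$ we have $|v_{ki}-F|\le2^{k+2}$. Outside this set, $\varphi_{ki}$ and its gradient vanish a.e. Consequently
$$|H_k|\le8\delta\theta_k,\qquad |\nabla H_k|\le C\Big(|\nabla F|+2^k\sum_i|\nabla\varphi_{ki}|\Big)\mathbf 1_{Z_k}.$$

Each point lies in at most four sets $Z_k$, and $\delta\le|F|$. By (10), the series $G=F+\sum_kH_k$ converges in $W^{1,p}$, with $\|G\|\le C\|F\|$ and $|G-F|\le8\delta$. Where $\delta=0$, we have $G=F\in V$. Elsewhere, $G=\sum_{k,i}\theta_k\varphi_{ki}v_{ki}\in V$.

For general $F$, the truncations $F_r=F\min\{1,r/|F|\}$ converge to $F$ in $W^{1,p}$ as $r\to\infty$. Construct $G_r$ from $F_r$ as above, fix a linear projection $\Pi$ onto $V$, and put $G=G_r+\Pi(F-F_r)$. The norm bound holds for large $r$. Both $F_r$ and $F-F_r$ are pointwise multiples of $F$ with factors in $[0,1]$. Hence $|G-F|\le(8+\|I-\Pi\|)\operatorname{dist}(F,V)$. ∎

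Proposition 5 also holds for $F\in BV(\mathbb R^n;\ell^1_m)$, with $G\in BV$ and with $\|F\|$ the sum of the $BV$ norms of the coordinates. To see this, apply the case $p=1$ to mollifications of $F$. Then pass to a subsequence along which both maps converge in $L^1_{\rm loc}$ and almost everywhere.

## 5. Proof of Theorem A

A *lift* of a subspace $Z\subset X/N$ is a linear map $L:Z\to X$ such that $Lz$ represents $z$ for every $z\in Z$.

**Proposition 6.** *Let $X=W^{1,p}(\mathbb R^n)$ with $1\le p<\infty$, or let $X=BV(\mathbb R^n)$ and $p=1$. If $N\subset X$ is an ideal, every finite-dimensional $Z\subset X/N$ has a lift of norm at most $C(n,p)$.*

*Proof.* We first show that, whenever $z_1,\dots,z_m$ span $Z$, some lift satisfies
$$\sum_i\|Lz_i\|^p\le C_0^p\sum_i\|z_i\|^p,\qquad C_0=C_0(n,p).\tag{11}$$
Choose representatives $f_i$ with $\|f_i\|\le2\|z_i\|$. Regard $F=(f_i)$ as a map into $Y=\ell^p_m$, so that $\|F\|^p=\sum_i\|f_i\|^p$. Let
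$$\mathcal R=\Big\{c\in\mathbb R^m:\sum_ic_iz_i=0\Big\},\qquad V=\mathcal R^\perp,$$
and take $G=(g_i)$ from Proposition 5. Since $G$ takes values in $V$, the rule $Lz_i=g_i$ defines a linear map, and this map satisfies (11).

Let $c^1,\dots,c^r$ be a basis of $\mathcal R$. Each function $c^\nu\cdot F$ lies in $N$. For some finite $C'$,
$$|g_i-f_i|\le C(Y,V)\operatorname{dist}(F,V)\le C'\sum_\nu|c^\nu\cdot F|.$$
Since $N$ is an ideal, $g_i-f_i\in N$. Thus $L$ is a lift.

Now let $z_1,\dots,z_m$ be a $1/2$-net in the unit sphere of $Z$. The set
$$\mathcal K=\{t\in\mathbb R^m:\text{some lift has }\|Lz_i\|^p\le t_i\text{ for all }i\}$$
is nonempty and convex. Suppose it misses $\{t:t_i<(2C_0)^p\text{ for all }i\}$. Separation then gives a probability vector $\lambda$ such that every lift satisfies
$$\sum_i\lambda_i\|Lz_i\|^p\ge(2C_0)^p.$$
For small $\varepsilon>0$, this contradicts (11) applied to the vectors $(\lambda_i+\varepsilon)^{1/p}z_i$. So some lift has $\|Lz_i\|\le2C_0$ for all $i$, and hence $\|L\|\le4C_0$. ∎

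*Proof of Theorem A.* Give $W^{1,p}$, $1<p<\infty$, its weak topology. Give $BV$ the topology of $L^1_{\rm loc}$. In both cases closed norm balls are compact, and the ideal in the theorem is closed.

For each finite-dimensional $Z\subset X/N$, take a lift $L_Z$ from Proposition 6, and set $L_Zz=0$ for $z\notin Z$. Direct these subspaces by inclusion. By Tychonoff's theorem, a subnet of $(L_Z)$ converges pointwise to a map $L$ with $\|Lz\|\le C\|z\|$. Any two given vectors eventually belong to $Z$, so $L$ is linear. Each coset of $N$ is closed, so $Lz$ represents $z$. ∎

**Remark.** Theorem A(1) also holds for $W^{1,p}_\sigma(\mathbb R^n)$ with a Muckenhoupt weight $\sigma\in A_p$, and the constant then depends also on $[\sigma]_{A_p}$. In Lemma 4, choose $1<q<p$ with $\sigma\in A_{p/q}$. Then $\|w\|_{L^p_\sigma}\le C\|g\|_{L^p_\sigma}$, and the rest of the proof is unchanged.

## 6. Proof of Theorem B

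The compactness argument above only produces extensions in $BV$. To stay in $W^{1,1}$, we decompose functions into absolutely summable finite-rank pieces and lift each piece separately.

A Banach space has the *$\lambda$-bounded approximation property* ($\lambda$-BAP) if its identity can be approximated on each finite set by finite-rank operators of norm at most $\lambda$. We use two published results:

- The space $BV(\mathbb R^n)$ has the $\lambda$-BAP for some $\lambda=\lambda(n)$ [ACPP].
- The principle of local reflexivity [JRZ]: given a Banach space $Z$, a finite-dimensional $H\subset Z^{**}$ and finitely many elements of $Z^*$, there is a linear map $H\to Z$ of norm at most $2$ preserving the pairings with those elements.

**Lemma 7.** *Let $D$ be a weak\*-closed subspace of $\ell^1=c_0^*$ with the $\lambda$-BAP, where $\lambda\ge1$. Let $\pi:X\to D$ be a bounded operator from a Banach space. Suppose $\pi$ has a linear right inverse of norm at most $B$ on each finite-dimensional subspace of $D$. Then it has a linear right inverse on $D$ of norm at most $CB\lambda$, with $C$ absolute.*

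*Proof.* Write $D=Z^*$, where $Z$ is a quotient of $c_0$. Apply local reflexivity to the span of the coefficient functionals of a finite-rank operator on $D$, taken with respect to a basis of its range. This makes the operator weak\*-continuous, at most doubles its norm, and preserves its values on a prescribed finite set.

Since $D$ is separable, we obtain weak\*-continuous finite-rank operators $R_k$ with $\|R_k\|\le2\lambda$ and $R_ka\to a$ in norm for every $a\in D$.

Let $\mathcal B$ be the unit ball of $D$, which is weak\*-compact. Put $\|a\|_I=\sum_{i\in I}|a_i|$ and $\kappa=2(1+2\lambda)$. We claim that, given $M$ and $\varepsilon>0$, all sufficiently large $k$ satisfy
$$\|a-R_ka\|\le\kappa\|a\|_{(M,\infty)}+\varepsilon\qquad(a\in\mathcal B).\tag{12}$$
Otherwise, along a subsequence, there are counterexamples $a^k$ converging coordinatewise to some $a\in\mathcal B$. Fatou's lemma gives $\|a^k-a\|\le2\|a^k\|_{(M,\infty)}+o(1)$. Hence
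$$\|a^k-R_ka^k\|\le(1+2\lambda)\|a^k-a\|+\|a-R_ka\|\le\kappa\|a^k\|_{(M,\infty)}+o(1),$$
a contradiction.

If $k$ and $l$ both satisfy (12), then for all sufficiently large $M'$,
$$\|(R_l-R_k)a\|<2\kappa\|a\|_{(M,M']}+3\varepsilon\qquad(a\in\mathcal B).\tag{13}$$
Indeed, the subsets of $\mathcal B$ where (13) holds are relatively weak\*-open, increase with $M'$, and cover $\mathcal B$.

Start with $M_1=0$ and $M_2=1$, and choose increasing sequences recursively. Choose $k_j$ so that (12) holds with $M=M_j$ and $\varepsilon=2^{-j}$ for all $k\ge k_j$. Once $k_{j+1}$ is chosen, take $M_{j+2}$ so that (13) holds for $k_j,k_{j+1}$ on $(M_j,M_{j+2}]$.

Put $U_0=R_{k_1}$ and $U_j=R_{k_{j+1}}-R_{k_j}$. Each integer lies in at most two of the intervals $(M_j,M_{j+2}]$. Therefore
$$a=\sum_{j\ge0}U_ja,\qquad \sum_{j\ge0}\|U_ja\|\le(2\lambda+4\kappa+3)\|a\|.$$
Let $L_j$ be a right inverse of $\pi$ on $U_jD$ with norm at most $B$. Then $La=\sum_jL_jU_ja$ is the required operator. ∎

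*Proof of Theorem B.* We may assume $\emptyset\ne\Omega\ne\mathbb R^n$. A constant $A\ge1$ as in the statement exists by the open mapping theorem.

Take a standard Whitney decomposition of $\Omega$, and subdivide cubes of side greater than $1$ into unit cubes. Write $\ell_Q$ for the side length and $Q\sim Q'$ for touching cubes. Touching cubes have side ratio at most $4$. The open cubes $Q^*=\operatorname{int}(\frac98Q)$ lie in $\Omega$, have bounded overlap, and miss $\frac12Q'$ for $Q'\ne Q$.

Let $\{\eta_Q\}$ be a smooth partition of unity on $\Omega$, with $\eta_Q\in C_c^\infty(Q^*)$ and $|\nabla\eta_Q|\le C/\ell_Q$. Then $\eta_Q=1$ on $\frac12Q$.

Let $D$ be the space of real families $a=(a_Q)$ with
$$\|a\|_D=\sum_Q\ell_Q^n|a_Q|+\sum_{Q\sim Q'}\ell_Q^{n-1}|a_Q-a_{Q'}|<\infty.$$
The weighted values and differences embed $D$ isometrically in $\ell^1$. The image is weak\*-closed, because it is defined by linear relations that each involve finitely many coordinates. Define
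$$(\mathcal Af)_Q=f_{\frac12Q},\qquad Ja=\sum_Qa_Q\eta_Q,$$
where $f_{\frac12Q}$ is the average of $f$ over $\frac12Q$. We need three facts, whose constants depend only on $n$.

**(a)** *The map $J:D\to W^{1,1}(\Omega)$ is bounded and $\mathcal AJ=I$.* For the bound, use $\nabla Ja=\sum_{Q'\sim Q}(a_{Q'}-a_Q)\nabla\eta_{Q'}$ on $Q$.

**(b)** *The map $\mathcal A:BV(\Omega)\to D$ is bounded.* This follows from the Poincaré inequality
$$\int_{Q^*}|f-f_{\frac12Q}|\le C\ell_Q|Df|(Q^*)\tag{14}$$
and the bound $|Q^*\cap Q'^*|\ge c\ell_Q^n$ for $Q\sim Q'$.

**(c)** *If $f\in W^{1,1}(\Omega)$ and $\mathcal Af=0$, its zero extension $f^0$ belongs to $W^{1,1}(\mathbb R^n)$ and $\|f^0\|\le C\|f\|$.* By (14), the series $\sum_Q\eta_Qf$ converges absolutely in $W^{1,1}(\mathbb R^n)$ with this bound.

Let $T:BV(\mathbb R^n)|_\Omega\to BV(\mathbb R^n)$ be given by Theorem A. By the extension hypothesis, $TJ:D\to BV(\mathbb R^n)$ is defined and has norm at most $CA$. By (a) and (b), it has the bounded left inverse $F\mapsto\mathcal A(F|_\Omega)$. Composing these maps with finite-rank approximations on $BV(\mathbb R^n)$ shows that $D$ has the $CA$-BAP.

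Define $\pi:W^{1,1}(\mathbb R^n)\to D$ by $\pi F=\mathcal A(F|_\Omega)$. For finite-dimensional $Z\subset D$, apply Proposition 6 to $JZ\subset W^{1,1}(\mathbb R^n)|_\Omega$. This gives a right inverse of $\pi$ on $Z$ of norm at most $CA$. Lemma 7 now gives a linear right inverse $L:D\to W^{1,1}(\mathbb R^n)$ of norm at most $CA^2$.

For $f\in W^{1,1}(\Omega)$, the function $f-(L\mathcal Af)|_\Omega$ lies in the kernel of $\mathcal A$. By (c),
$$Ef=L\mathcal Af+\big(f-(L\mathcal Af)|_\Omega\big)^0$$
defines a linear extension operator into $W^{1,1}(\mathbb R^n)$ of norm at most $C(n)A^2$. ∎

## 7. Proof of Theorem C

Construct $\mathcal C\subset[1,2]$ by removing, at step $k\ge1$, the open middle interval of length $4^{-k}$ from each remaining interval. Each interval of generation $k$ has length at most $2^{-k}$ and meets $\mathcal C$ in measure $2^{-k-1}$. Hence
$$S=\{x\in\mathbb R^2:|x|\in\mathcal C\}\times[0,1]^{n-2}$$
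is compact and Ahlfors $n$-regular. Suppose it has a bounded linear extension operator.

**Step 1: reduction to a cylinder.** Let $\mathcal W$ be the complex space $W^{1,1}((\frac12,3)\times\mathbb T)$, with coordinates $(s,\theta)$ and normalized measure on $\mathbb T$.

Given $f\in\mathcal W$, regard it as a function on $\mathbb R^n$ using polar coordinates and a fixed cutoff equal to $1$ on $S$. Extend its restriction to $S$, average over $[0,1]^{n-2}$, and restrict to the annulus. This defines a bounded operator $T$ on $\mathcal W$ such that $Tf=f$ on $\mathcal C\times\mathbb T$, and $Tf$ depends only on $f|_{\mathcal C\times\mathbb T}$.

After averaging over rotations, we may assume that $T$ commutes with them. It then acts on the $m$-th Fourier coefficient through an operator $T_m$ on $W^{1,1}(\frac12,3)$. Write
$$\Phi(f,O)=\int_{O\times\mathbb T}|\partial_sTf|.$$

Consider open intervals $O\Subset(\frac12,3)$ that meet $\mathcal C$. A *wall in $O$* is a real Lipschitz function that is nondecreasing in $s$, equals $0$ to the left of $O$, equals $1$ to its right, and satisfies $\|\partial_\theta f\|_1\le|O|$. Every wall has norm at most $6$. Thus
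$$\beta=\inf_O\ \sup\{\Phi(f,O):f\text{ is a wall in }O\}$$
is finite. We show that every such $O$ has a wall with $\Phi(f,O)\ge\beta+1/32$, a contradiction.

Fix $O$ and put $\varepsilon=1/64$. Choose a gap $I=(a,a')$ of $\mathcal C$ with $\overline I\subset O$. Choose disjoint open intervals $O_k\subset O\cap(a-d_k,a)$ meeting $\mathcal C$, where $d_k\downarrow0$ and $d_k<|I|$. Take walls $f_k$ in $O_k$ with $\Phi(f_k,O_k)\ge\beta-\varepsilon$, and let $h_k(s)$ be their averages in $\theta$.

**Step 2: a frequency that separates the walls.** We claim that, after passing to a subsequence, there is $m\in\mathbb Z$ with
$$\liminf_{l\to\infty}\int_I\big|\big(T_m(h_k-h_l)\big)'\big|\ge\tfrac12\quad\text{for every }k.\tag{15}$$

Let $b_k$ equal $h_k$ for $s\le a$, decrease linearly to zero on $[a,a+d_k]$, and vanish afterwards. Then $\|b_k'\|_1=2$, $\|b_k\|_1\le2d_k$, and $b_k-b_l=h_k-h_l$ on $\mathcal C$.

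Put $v_{k,m}=T_mb_k$. This function is continuous and equals $b_k$ a.e. on $\mathcal C$, so $v_{k,m}(a)=1$. For every trigonometric polynomial $g$,
$$\limsup_k\|T(b_kg)\|_{\mathcal W}\le2\|T\|\,\|g\|_1.\tag{16}$$
By Helly's theorem and diagonalization, we may assume that $v_{k,m}\to v_m$ pointwise on $I$ for every $m$, with $v_m$ of bounded variation. Taking $g=e^{im\theta}$ in (16) gives
$$|m|\int_I|v_m|\le2\|T\|.\tag{17}$$

Also $|\hat g(m)v_{k,m}'(s)|\le\int_{\mathbb T}|\partial_sT(b_kg)|\,d\theta$. Integrate this over finitely many disjoint intervals $(s_j',s_j)\Subset I$, using any frequency $m_j$ on the $j$-th interval. Let $k\to\infty$, and then let $g$ run through the Fejér kernels. By (16),
$$\sum_j|v_{m_j}(s_j)-v_{m_j}(s_j')|\le2\|T\|.\tag{18}$$

Suppose $|v_m(a+)|>1/2$ for every $m$. Using (17), we could recursively choose frequencies $m_j$ and points $s_1>s_1'>s_2>\dots>a$ in $I$ with $|v_{m_j}(s_j)|<1/4$ and $|v_{m_j}(s_j')|>1/2$. This contradicts (18).

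So fix $m$ with $|v_m(a+)|\le1/2$. The function $T_m(h_k-h_l)=v_{k,m}-v_{l,m}$ vanishes at $a$. The left side of (15) is therefore at least $|v_{k,m}(s)-v_m(s)|$ for every $s\in I$. Letting $s\downarrow a$ proves (15).

**Step 3: mixing two walls.** Choose $k_0$ with $(2+|m|)d_{k_0}\le|O|$, and take a finite set of more than $6\|T\|/\varepsilon$ indices $k\ge k_0$. For sufficiently large $l$, all these indices satisfy
$$\Phi(f_k,O_l)\le\varepsilon,\qquad \int_I\big|\big(T_m(h_k-h_l)\big)'\big|\ge\tfrac14.$$
The first inequality holds because $|O_l|\to0$, and the second follows from (15). Fix such an $l\ge k_0$. Since $\sum_k\Phi(f_l,O_k)\le6\|T\|$, one of our indices $k$ also has $\Phi(f_l,O_k)\le\varepsilon$.

For $\gamma\in\mathbb T$, put
$$f^\gamma=\tfrac12(f_k+f_l)+\tfrac12\cos(m\theta+\gamma)(f_k-f_l).$$
For each $\theta$, this is a convex combination of $f_k$ and $f_l$. Moreover, $\|\partial_\theta f^\gamma\|_1\le(2+|m|)d_{k_0}\le|O|$. Hence $f^\gamma$ is a wall in $O$.

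By convexity and the triangle inequality,
$$\int_{\mathbb T}\Phi(f^\gamma,O_k\cup O_l)\,d\gamma\ge\Phi\big(\tfrac12(f_k+f_l),O_k\cup O_l\big)\ge\beta-2\varepsilon.$$
Also $\int_{\mathbb T}e^{-i\gamma}f^\gamma\,d\gamma=\frac14e^{im\theta}(f_k-f_l)$. Taking the $m$-th Fourier coefficient in $\theta$ gives
$$\int_{\mathbb T}\Phi(f^\gamma,I)\,d\gamma\ge\tfrac14\Phi\big(e^{im\theta}(f_k-f_l),I\big)\ge\tfrac14\int_I\big|\big(T_m(h_k-h_l)\big)'\big|\ge\tfrac1{16}.$$
The intervals $I,O_k,O_l$ are disjoint subsets of $O$. Some $\gamma$ therefore satisfies
$$\Phi(f^\gamma,O)\ge\beta-2\varepsilon+\tfrac1{16}=\beta+\tfrac1{32}.$$
Since $O$ was arbitrary, this contradicts the definition of $\beta$. ∎
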